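\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\ot}{\tilde O}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Below the Sampling Barrier: Approximating Hypergraph Cuts\\ in a Stream with $\ot(1/\epsilon^{2-2/r})$ Bits Per Vertex}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\thispagestyle{empty}
\setcounter{page}{0}

\begin{abstract}
Two basic tasks in graph sketching are to store a short summary from which any one cut can be estimated within $1\pm\epsilon$, and to approximate the \emph{minimum cut} in one pass over a stream of updates. For graphs on $n$ vertices both take $\tilde\Theta(n/\epsilon)$ bits. For hypergraphs of rank $r\ge4$ the best known solution is to keep a cut sparsifier, which takes $\ot(n/\epsilon^2)$ bits, while the best known lower bound is the $\Omega(n/\epsilon)$ inherited from graphs.

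We close this gap for every constant rank, and \emph{neither} end of it is the answer. Both tasks have space complexity $\tilde\Theta(n/\epsilon^{2-2/d})$, where $d$ is $r$ rounded down to an even number, until this reaches the cost $\tilde\Theta(n^d)$ of an exact solution. Thus ranks $4$ and $5$ take $\tilde\Theta(n/\epsilon^{3/2})$ bits, and ranks $6$ and $7$ take $\tilde\Theta(n/\epsilon^{5/3})$. For cuts into three or more parts the same holds with $d=r$. The algorithms allow arbitrary increments and decrements of the weights, and the lower bounds need only insertions.

We follow the idea that Kopelowitz and Porat used for Hamming distances: recover the heavy hitters approximately, and use them to cancel most of the variance of an unbiased estimator. Here the heavy hitters depend on a query that arrives after the stream has ended. We deal with this using two ingredients. One is a \emph{predictor} that is usually right on the hyperedges that are hard to sample, and whose total can be computed exactly. The other is a family of hash tables, one for each scale, that samples the predictor's mistakes.
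\end{abstract}

\newpage
\section{Introduction}\label{sec:intro}

Cuts are among the main quantities that one wishes to retain when a network is too large to store. We consider hypergraphs on the vertex set $V=\{1,\ldots,n\}$ of \emph{rank} $r$, meaning that each hyperedge has at most $r$ vertices. Weights are nonnegative integers bounded by $n^{O(1)}$. A \emph{labeling} $x:V\to\{0,\ldots,n-1\}$ partitions $V$ into classes, and $\cut(x)$ is the total weight of the hyperedges that meet more than one class. A \emph{$k$-cut} is a labeling with exactly $k$ nonempty classes, and a \emph{cut} is a $2$-cut. Throughout, $r$ and $k$ are constants, $0<\epsilon\le\frac12$, and $\ot$ hides factors polylogarithmic in $n$.

We study two problems. A \emph{for-each cut sketch} is a randomized summary of the hypergraph that, for every fixed cut $x$, yields a $1\pm\epsilon$ approximation of $\cut(x)$ with probability at least $\frac23$. In the \emph{streaming minimum cut problem} the hypergraph arrives as a sequence of additive updates to the weights, and after one pass we must approximate the weight of its minimum cut within $1\pm\epsilon$.

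Both problems are solved by a cut sparsifier, which preserves all cuts at once. Kogan and Krauthgamer~\cite{KK15} showed that hypergraphs of constant rank have sparsifiers with $\ot(n/\epsilon^2)$ hyperedges, and Chen, Khanna and Nagda~\cite{CKN20} removed the dependence on the rank. Guha, McGregor and Tench~\cite{GMT15}, and later Khanna, Putterman and Sudan~\cite{KPS24}, constructed sparsifiers under insertions and deletions, using $\ot(n/\epsilon^2)$ bits when the rank is constant.

For graphs one can do better. Andoni et al.~\cite{ACKQWZ16} gave a for-each cut sketch of $\ot(n/\epsilon)$ bits. Ding et al.~\cite{DGLLNSW25} obtained this bound for minimum cut in insertion-only streams, and recently Liu, Nguyen, Shah and Woodruff~\cite{LNSW26} handled streams with deletions, by means of a linear for-each sketch. The results for graphs extend to rank $3$, since a hyperedge on three vertices has the same cut function as a triangle of half its weight.

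\paragraph{Known lower bounds.}
A summary that preserves all cuts of a graph needs $\Omega(n/\epsilon^2)$ bits~\cite{ACKQWZ16}, so better sparsifiers cannot help. For our two problems, however, the known lower bound is only $\Omega(n/\epsilon)$~\cite{ACKQWZ16,DGLLNSW25}. As far as we know, every exponent of $1/\epsilon$ between $1$ and $2$ was still possible for each constant rank $r\ge4$, even for a sketch built offline with unlimited time.

\paragraph{The challenge -- too few samples per vertex.}
If each vertex stores $D$ numbers, then standard linear sketches provide about $D$ samples from the hyperedges that cross a given cut. For a cut of weight $W$, the resulting estimate has variance about $W^2/D$, and so $D$ must be about $1/\epsilon^2$ (see Section~\ref{sec:basic}). When the crossing hyperedges are spread over many vertices, these vertices can pool their memory and supply more samples. The trouble comes from vertices, and pairs of vertices, that carry a large share of the cut. They depend on the query, and they need not have large degree.

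In a graph, one endpoint of a crossing edge determines the side of the other, and so the crossing weight at a vertex is a linear function of the query. In a hypergraph, the crossing weight at a vertex is a polynomial of degree up to $r-1$ in the query.

\subsection{Our results and techniques.}

We determine the space complexity of both problems up to polylogarithmic factors. Let
\[
\Phi_d \;=\; n\cdot\min\left\{\frac1{\epsilon^{2-2/d}},\; n^{d-1}\right\}.
\]

\begin{theorem}\label{thm:two}
Fix $r\ge2$ and let $d=2\lfloor r/2\rfloor$. For hypergraphs of rank $r$ there exist
\begin{enumerate}
\item a for-each cut sketch of $\ot(\Phi_d)$ bits that is a linear function of the weights, and
\item an algorithm for the streaming minimum cut problem that uses $\ot(\Phi_d)$ bits.
\end{enumerate}
Both run in polynomial time and succeed with high probability. Conversely, solving either problem with probability $\frac23$ requires $\Omega(\Phi_d)$ bits, even if the sketch need not be linear and the stream has no deletions.
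\end{theorem}

The rounding of the rank is special to two-way cuts.

\begin{theorem}\label{thm:many}
Fix $r\ge2$ and $k\ge3$. Theorem~\ref{thm:two} holds for $k$-cuts and minimum $k$-cut with $d=r$.
\end{theorem}

For example, in rank $3$ the minimum cut takes $\tilde\Theta(n/\epsilon)$ bits but the minimum $3$-cut takes $\tilde\Theta(n/\epsilon^{4/3})$. The case $d=2$ corresponds to graphs, and we claim nothing new for it.

\paragraph{Intuition.}
Kopelowitz and Porat~\cite{KP15} reduced the time for approximating text-to-pattern Hamming distances from $\ot(1/\epsilon^2)$ to $\ot(1/\epsilon)$ per alignment. They trace the variance of the usual estimator to heavy pairs of characters, and correct the estimator with a rough approximation of those pairs. The correction adds no bias, and the variance that remains depends only on the error of the approximation. To find the pairs they hash the two coordinates separately, at logarithmically many scales.

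We use this plan with $d$-tuples of vertices in the place of pairs of characters. If each coordinate is hashed to $q$ values, then we get a grid of $q^d$ cells, of which each vertex meets only $O(q^{d-1})$. We would like to have the accuracy of one sample per cell, so that $q^d\approx1/\epsilon^2$. The cost per vertex is then $q^{d-1}\approx1/\epsilon^{2-2/d}$.

\paragraph{Predicting the heavy hyperedges.}
Let $\alpha$ be the largest number such that all vertices on one side of a crossing hyperedge carry at least an $\alpha$ fraction of the cut each. These vertices may force us to sample the hyperedge $q\alpha$ times less often than we would like. We construct a predictor of its contribution that errs with probability $\ot(\frac1{q\alpha})$, which offsets this loss. Within a cell of the grid the predictor is a sum of terms that each involve one vertex, so its total over all hyperedges can be read from counters. This is done in Section~\ref{sec:predictor}.

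\paragraph{Sampling the mistakes.}
The total error of the predictor is estimated in Section~\ref{sec:tables}, using two-dimensional tables of all sizes up to $q\times q$. Each hyperedge is sampled from the table in which it is least crowded. Some hyperedges are neither predicted well nor sampled often, because of heavy \emph{pairs} of light vertices. We show that there are few of them, so that recovering their weights approximately is enough.

\paragraph{Other sources.}
Summing signed incidence vectors in order to cancel the uncut edges is due to Ahn, Guha and McGregor~\cite{AGM12}, and edges are also signed relative to the query in~\cite{LNSW26}. Storing a linear term exactly and sampling the rest appears in~\cite{ACKQWZ16}. The grid is the one used for distributed joins by Afrati and Ullman~\cite{AU10}. Our lower bound extends to higher order the encoding by tensor products of Hadamard vectors that Cheng et al.~\cite{CLLTWZ24} used for directed graphs. It is also related to the reconstruction of a database from its marginals~\cite{KRSU10}.

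\section{Preliminaries}\label{sec:prelim}

Fix $d\ge2$. Our algorithm works with ordered tuples $e=(v_1,\ldots,v_d)\in V^d$, possibly with repeated vertices, that have integer weights $0\le w_e\le n^{O(1)}$. A hyperedge with at most $d$ vertices becomes a tuple by sorting it and repeating its last vertex as needed.

Fix a labeling $x$ and write $x(e)=(x(v_1),\ldots,x(v_d))$. A pair of positions $(i,j)$ is \emph{split} in $e$ if $x(v_i)\ne x(v_j)$, and $e$ is \emph{cut} if it has a split pair. Let $W$ be the total weight of the cut tuples. A \emph{cost function} $f$ maps $d$-tuples of labels to $[-1,1]$ and is zero on constant tuples. Our aim is to estimate
\[
F=\sum_e w_e f(x(e))
\]
within $\pm\epsilon W$. If $f$ equals $1$ on all non-constant tuples then $F=W=\cut(x)$.

All of our estimators return $0$ when $W=0$, so we assume $W>0$ and define the \emph{shares}
\[
\mu_i(u)=\frac1W\sum_{e\text{ cut},\ v_i=u}w_e,
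\qquad
\mu_{ij}(u,v)=\frac1W\sum_{e\text{ cut},\ v_i=u,\ v_j=v}w_e .
\]
Thus $\sum_u\mu_i(u)=1$ and $\sum_v\mu_{ij}(u,v)=\mu_i(u)$.

\paragraph{Stored vectors and query vectors.}
Labels have $B=\lceil\log_2n\rceil$ bits. Let $S_p$ be the set of vertices whose label has a $1$ in bit $p$. A \emph{view} is a triple $(i,j,p)$ consisting of two different positions and a bit. It gives each tuple the sign
\[
s(e)=\one[v_i\in S_p]-\one[v_j\in S_p],
\]
and it \emph{sees} $e$ if $s(e)\neq0$. A view sees only cut tuples, and if $(i,j)$ is split in $e$ then some view $(i,j,p)$ sees $e$. Writing $\one_e$ for a unit vector, every set $C$ of tuples satisfies
\begin{equation}\label{eq:local}
\sum_{e\in C}w_es(e)\one_e=\sum_{u\in S_p}\Big(\sum_{e\in C,\ v_i=u}w_e\one_e-\sum_{e\in C,\ v_j=u}w_e\one_e\Big).
\end{equation}
The vector in parentheses does not depend on $x$. If every vertex $u$ stores a linear sketch of it, all with the same seed, then once $x$ is known we obtain the sketch of the left side by addition. A vertex that occurs in $C$ in neither position $i$ nor position $j$ stores nothing.

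\paragraph{Standard sketches.}
All sketched vectors have integer entries, and their dimensions and entries are bounded by $n^{O(1)}$. The size of a sketch includes its seed. High probability means $1-n^{-c}$ for a constant $c$ of our choice.

\begin{theorem}\label{thm:tools}
There are linear sketches of a vector $z$ that return, with high probability:
\begin{enumerate}
\item a number in $[\|z\|_1,2\|z\|_1]$, using $\ot(1)$ bits~\cite{Indyk06,KNW10};
\item for a given $m\ge1$, an integer vector $\hat z$ with $\|z-\hat z\|_\infty\le\|z\|_1/m$, using $\ot(m)$ bits~\cite{CCF02,CM05}.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor:sparse}
There is a linear sketch of $\ot(m)$ bits that with high probability returns an integer vector $z'$ such that $|z_e-z'_e|\le\min\{|z_e|,\|z\|_1/m\}$ for all $e$.
\end{cor}
\begin{proof}
Let $\eta=\|z\|_1/(5m)$. Obtain $\tilde\eta\in[\eta,2\eta]$, and $\hat z$ with error at most $\eta$. Put $z'_e=\hat z_e$ if $|\hat z_e|>2\tilde\eta$, and $z'_e=0$ otherwise. In the first case the error is at most $\eta\le|z_e|$. In the second it equals $|z_e|\le5\eta$.
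\end{proof}

\paragraph{Conventions for the analysis.}
We invoke Theorem~\ref{thm:tools} polynomially many times, always on a vector that is independent of the seed of the sketch in question. In the analysis we replace any answer that violates its guarantee by the exact answer. With high probability this changes nothing, and it allows us to assume that the guarantees always hold. All expectations and variances refer to this modified process. Different sketches and hash functions use independent seeds unless we say otherwise. Finally, $q\le n$ is a power of two that is chosen in Section~\ref{sec:algo}, and $D=q^{d-1}$.

\section{The Sampling Algorithm}\label{sec:basic}

We first present an algorithm that attains the known bound of $\ot(n/\epsilon^2)$ bits, since the new algorithm reuses its main component. That component imitates the sampling of each coordinate of a vector with probability proportional to its magnitude, capped at $1$. It is a version of the recursive sketches of Indyk and Woodruff~\cite{IW05} and Braverman and Ostrovsky~\cite{BO13}. We include a proof because we need the exact form of the variance.

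\begin{lemma}\label{lem:sample}
For every $m\ge1$ there is a linear sketch of $z$ with $\ot(m)$ bits that, given any real vector $g$ independent of its seed, returns a value $Y$ with
\[
\E[Y]=\langle z,g\rangle,\qquad
\Var[Y]\le O(\log^2n)\sum_e g_e^2\,\tau\min\{|z_e|,\tau\},\qquad\text{where }\tau=\frac{\|z\|_1}{m}.
\]
\end{lemma}

\begin{proof}
Compute $z'$ by Corollary~\ref{cor:sparse}, condition on it, and let $y=z-z'$. By linearity, any other sketch of $z$ can be turned into a sketch of $y$. We give a sketch of $\ot(1)$ bits that yields $Z$ with
\begin{equation}\label{eq:Z}
\E[Z]=\langle y,g\rangle,\qquad \E[Z^2]\le O(\log^2n)\,\|y\|_1\sum_e|y_e|g_e^2 .
\end{equation}
We then let $Y$ be $\langle z',g\rangle$ plus the average of $m$ independent copies of $Z$. The lemma follows because $|y_e|\le\min\{|z_e|,\tau\}$, and in particular $\|y\|_1\le\|z\|_1$.

\emph{The tree.} Identify the coordinates with the field $GF(2^L)$, where $L=O(\log n)$, padding with zeros. Pick a uniform nonzero field element $\gamma$. A \emph{node} of level $\ell\in\{0,\ldots,L\}$ is the set of all $e$ for which $\gamma e$ starts with some given $\ell$ bits. Nodes of level $L$ are singletons, and two different coordinates share a node of level $\ell$ with probability at most $2^{-\ell}$. Let $R_\ell(e)$ be the sum of $|y_{e'}|$ over all $e'\ne e$ in the node of level $\ell$ that contains $e$. Then $\E[R_\ell(e)]\le2^{-\ell}\|y\|_1$.

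\emph{Decoding a node.} For a node $\nu$, let $\sigma=\sum_{e\in\nu}y_e$, and let $\sigma_t$ be the same sum over those $e\in\nu$ whose $t$-th bit is $1$. Define $\hat e$ to have a $1$ in bit $t$ exactly when $|\sigma_t|>|\sigma|/2$. Estimate the norm $\|y|_\nu-\sigma\one_{\hat e}\|_1$ by Theorem~\ref{thm:tools}, with the same seed at all nodes. If the estimate is at most $|\sigma|/2$ put $y^\nu=\sigma\one_{\hat e}$, and otherwise put $y^\nu=0$. We claim that if $\nu$ has level $\ell$, then $y^\nu$ is supported in $\nu$ and
\begin{equation}\label{eq:node}
|y_e-y^\nu_e|\le\min\{|y_e|,\,9R_\ell(e)\}\qquad\text{for all }e\in\nu .
\end{equation}
If $y^\nu\ne0$ then the norm is at most $|\sigma|/2$. So $\hat e\in\nu$ and $|y_{\hat e}-\sigma|\le|\sigma|/2\le|y_{\hat e}|$. Also $|y_{\hat e}-\sigma|\le R_\ell(\hat e)$, and so~\eqref{eq:node} holds wherever $y^\nu_e\ne0$. It remains to show that $|y_e|>9R_\ell(e)$ implies $y^\nu_e\ne0$. In that case $|\sigma|>8R_\ell(e)$. Each $\sigma_t$ is within $R_\ell(e)$ of $\sigma$ or of $0$, according to the $t$-th bit of $e$, and hence $\hat e=e$. The norm is at most $2R_\ell(e)$, so its estimate is less than $|\sigma|/2$. Thus $y^\nu_e=\sigma\neq0$.

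\emph{The estimator.} Let $y^{(\ell)}$ be the sum of $y^\nu$ over the nodes of level $\ell$, let $y^{(-1)}=0$, and let $\Delta^\ell=y^{(\ell)}-y^{(\ell-1)}$. By~\eqref{eq:node}, $\sum_\ell\Delta^\ell=y^{(L)}=y$. Pick in advance a uniform root-to-leaf path $\nu_0\supset\cdots\supset\nu_L$, and store the sums and the norm sketch only for these nodes. This suffices for computing
\[
Z=\sum_{\ell=0}^L2^\ell\sum_{e\in\nu_\ell}g_e\Delta^\ell_e .
\]
Averaging over the path gives $\E[Z]=\langle y,g\rangle$. Each inner sum has at most two nonzero terms, so by the Cauchy--Schwarz inequality,
\[
\E[Z^2]\le2(L+1)\sum_{\ell=0}^L2^\ell\sum_eg_e^2\,\E[(\Delta_e^\ell)^2].
\]
By~\eqref{eq:node} we have $(\Delta^0_e)^2\le4|y_e|\|y\|_1$. For $\ell\ge1$ we have $R_\ell(e)\le R_{\ell-1}(e)$, and so $(\Delta_e^\ell)^2\le36|y_e|R_{\ell-1}(e)$. In both cases $2^\ell\,\E[(\Delta^\ell_e)^2]\le72|y_e|\|y\|_1$, which proves~\eqref{eq:Z}.
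\end{proof}

The sampling algorithm applies Lemma~\ref{lem:sample} with $m=D$ to the vector $(w_es(e))_{e\in V^d}$ of each view. By~\eqref{eq:local} this takes $\ot(D)$ bits per vertex. Given $x$, it assigns every cut tuple to one view that sees it. In each view it uses $g_e=s(e)f(x(e))$ for the assigned tuples and $g_e=0$ for the rest. The sum of the answers has expectation $F$ and variance at most
\begin{equation}\label{eq:basic}
\ot(1)\sum_{e\text{ cut}}f(x(e))^2\cdot\frac WD\cdot w_e=\ot\left(\frac{W^2}{D}\right).
\end{equation}
Hence $D=\ot(1/\epsilon^2)$ gives error $\epsilon W$.

\section{New Algorithm}\label{sec:algo}

We will gain a factor of $q$ over~\eqref{eq:basic} while still using $\ot(D)$ bits per vertex. For some tuples we do so by shrinking the factor $f(x(e))^2$, and for others by shrinking the factor $W/D$. Which of the two is possible for a cut tuple $e$ is governed by
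\begin{align*}
\alpha(e)&=\min_{(i,j)\text{ split in }e}\ \max\{\mu_i(v_i),\ \mu_j(v_j)\},\\
\kappa(e)&=\min_{(i,j)\text{ split in }e}\ \max\Big\{\mu_i(v_i),\ \mu_j(v_j),\ \sqrt{\mu_{ij}(v_i,v_j)}\Big\}.
\end{align*}
Clearly $0\le\alpha(e)\le\kappa(e)\le1$. The next lemma, proven in Section~\ref{sec:predictor}, says that tuples with large $\alpha(e)$ can be predicted.

\begin{lemma}\label{lem:predictor}
There is a linear sketch of $\ot(nD)$ bits that, given $x$ and $f$, yields a function $G:V^d\to[-2d,2d]$ and the exact value of $\sum_ew_eG(e)$. The function $G$ is zero on uncut tuples, and every cut tuple $e$ with $\alpha(e)>0$ satisfies
\[
\Pr[G(e)\ne f(x(e))]=O\left(\frac{\log n}{q\,\alpha(e)}\right).
\]
\end{lemma}

The following one, proven in Section~\ref{sec:tables}, says that tuples with small $\kappa(e)$ can be sampled.

\begin{lemma}\label{lem:tables}
There is a linear sketch of $\ot(nD)$ bits, whose seed consists of two independent parts, such that for every fixed $x$ the following holds with high probability over the first part. For every $g:V^d\to\mathbb R$ that is zero on uncut tuples, the sketch yields a value $Y$ that satisfies, over the second part,
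\[
\E[Y]=\sum_ew_eg(e),\qquad
\Var[Y]\le O(\log^2n)\sum_{e\text{ cut}}g(e)^2\rho(e)\min\{w_e,\rho(e)\},
\]
where $\rho(e)=\frac WD\big(\kappa(e)+\frac1q\big)$.
\end{lemma}

\begin{figure}[t]
\centering
\fbox{\begin{minipage}{0.88\textwidth}
\textsc{Estimate-Cut}$(x,f)$
\begin{enumerate}\itemsep0pt
\item Obtain $G$ and $P=\sum_ew_eG(e)$ from the sketch of Lemma~\ref{lem:predictor}.
\item Let $g(e)=f(x(e))-G(e)$ for every $e\in V^d$.
\item Obtain an estimate $Y$ of $\sum_ew_eg(e)$ from the sketch of Lemma~\ref{lem:tables}.
\item Return $X=P+Y$.
\end{enumerate}
\end{minipage}}
\caption{Answering a query.}\label{fig:main}
\end{figure}

The algorithm keeps these two sketches, with independent seeds, and answers a query as in Figure~\ref{fig:main}.

\paragraph{Bounding the variance.}
Fix a first part of the seed for which the conclusion of Lemma~\ref{lem:tables} holds. Whatever $G$ turns out to be, $\E[X\mid G]=F$. Therefore $\E[X]=F$ and
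\begin{equation}\label{eq:variance}
\Var[X]\le O(\log^2n)\sum_{e\text{ cut}}\E[g(e)^2]\,\rho(e)\min\{w_e,\rho(e)\}.
\end{equation}
We always have $|g(e)|\le2d+1$. We divide the sum into three cases, recalling that $Dq=q^d$.

\paragraph{The first case: $\kappa(e)\le1/q$.}
Here $\rho(e)\le2W/q^d$, so the term of $e$ is $O(w_eW/q^d)$. These terms add up to $O(W^2/q^d)$.

\paragraph{The second case: $\kappa(e)>1/q$ and $\alpha(e)\ge\kappa(e)/2$.}
Here $\rho(e)\le2W\kappa(e)/D$, and Lemma~\ref{lem:predictor} gives $\E[g(e)^2]=O(\frac{\log n}{q\kappa(e)})$. The term of $e$ is $O(w_eW\log n/q^d)$, and these terms add up to $O(W^2\log n/q^d)$.

\paragraph{The third case: $\kappa(e)>1/q$ and $\alpha(e)<\kappa(e)/2$.}
Group these tuples by the value $\lambda\in\{\frac1q,\frac2q,\frac4q,\ldots,\frac12\}$ for which $\lambda<\kappa(e)\le2\lambda$. Then $\alpha(e)<\lambda<\kappa(e)$.

\begin{lemma}\label{lem:count}
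For every $\lambda>0$, the number of cut tuples with $\alpha(e)<\lambda<\kappa(e)$ is $O(\lambda^{-d})$.
\end{lemma}
\begin{proof}
Call a position $t$ of such a tuple \emph{light} if $\mu_t(v_t)\le\lambda$, and \emph{heavy} otherwise. Since $\alpha(e)<\lambda$, some split pair $(i,j)$ consists of light positions. Since $\kappa(e)>\lambda$, every split pair $(t,t')$ of light positions has $\mu_{tt'}(v_t,v_{t'})>\lambda^2$. The vertices $v_i$ and $v_j$ have different labels, so every other light position forms a split pair with $i$ or with $j$.

Fix the set of light positions, the pair $(i,j)$, and for every other light position a choice of $i$ or $j$ with which it is split. There are $O(1)$ ways to do so. There are at most $\lambda^{-2}$ choices for $(v_i,v_j)$, because $\mu_{ij}$ sums to $1$. There are at most $1/\lambda$ choices for the vertex in each heavy position. Finally, if a light position $t$ is split with $i$, then $\mu_{it}(v_i,v_t)>\lambda^2$ while $\sum_v\mu_{it}(v_i,v)=\mu_i(v_i)\le\lambda$. This leaves at most $1/\lambda$ choices for $v_t$, and the same holds with $j$ in the place of $i$. The product of these bounds is $\lambda^{-d}$.
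\end{proof}

Each term in the group of $\lambda$ is $O(\rho(e)^2)=O(W^2\lambda^2/D^2)$. As $d\ge2$ and $\lambda\ge1/q$, the group contributes
\[
O\left(\frac{W^2\lambda^{2-d}}{D^2}\right)=O\left(\frac{W^2q^{d-2}}{q^{2d-2}}\right)=O\left(\frac{W^2}{q^d}\right).
\]
There are $\log_2q$ groups. Substituting the three cases into~\eqref{eq:variance}, we obtain
\[
\Var[X]=O\left(\frac{W^2\log^3n}{q^d}\right).
\]

\begin{theorem}\label{thm:core}
For every constant $d\ge2$ there is a linear sketch of $\ot(\Phi_d)$ bits that, for every fixed labeling $x$ and cost function $f$, returns $F\pm\epsilon W$ with high probability.
\end{theorem}
\begin{proof}
Let $q$ be the least power of two with $q^d\ge C\epsilon^{-2}\log^3n$, for a large constant $C$. Then $q^{d-1}=\ot(1/\epsilon^{2-2/d})$. If $q>n$, we store all weights in $\ot(n^d)=\ot(\Phi_d)$ bits. Otherwise $nD=\ot(\Phi_d)$, and by Chebyshev's inequality $|X-F|\le\epsilon W$ with probability at least $\frac23$. We return the median of $O(\log n)$ independent copies.
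\end{proof}

A query takes polynomial time, since it can afford to enumerate $V^d$.

\paragraph{From tuples to cuts.}
Taking $d=r$, and $f=1$ on non-constant tuples, gives the sketch of Theorem~\ref{thm:many}, and also that of Theorem~\ref{thm:two} when $r$ is even. Suppose that $r$ is odd and that the labels are $0$ and $1$. For $b\in\{0,1\}^r$ and a nonempty set $A$ of positions, let
\[
N_A(b)=1-\prod_{t\in A}b_t-\prod_{t\in A}(1-b_t),
\]
which indicates that $b$ is not constant on $A$. Expanding $\prod_t(1-b_t)$ and $\prod_t(1-(1-b_t))$ over subsets gives $N_{[r]}=\sum_{A\ne\emptyset}(-1)^{|A|}N_A$. Singletons contribute zero and $r$ is odd, so
\[
N_{[r]}=\frac12\sum_{2\le|A|\le r-1}(-1)^{|A|}N_A .
\]
Thus $\cut(x)$ is a signed combination of the weights of $x$ in fewer than $2^r$ hypergraphs of rank $r-1$, each obtained by restricting all tuples to one set $A$. Each of these weights is at most $\cut(x)$. We sketch each of the hypergraphs with $d=r-1$ and accuracy $\epsilon/2^r$.

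\paragraph{From cuts to the minimum cut.}
As in~\cite{ACKQWZ16,DGLLNSW25,LNSW26}, we use a crude sparsifier to list candidates. We need two known results.
\begin{itemize}
\item In one pass over updates to the polynomially bounded weights of a graph, and with $\ot(n)$ bits, one can compute with high probability a graph that preserves all cuts within $1\pm\frac13$~\cite{CKL22,LMW26}.
\item For constants $k$ and $\beta$, a graph whose minimum $k$-cut is positive has $n^{O(1)}$ $k$-cuts (as partitions) of weight at most $\beta$ times the minimum. They can be listed in polynomial time with high probability~\cite{KS96}.
\end{itemize}
Let $\Gamma$ be the graph in which each hyperedge is replaced by a star on its vertices, with the weight of the hyperedge on every edge. Then $\cut(x)\le\cut_\Gamma(x)\le(r-1)\cut(x)$ for all $x$. Alongside our sketch, and independently of it, we compute a sparsifier $\Gamma'$ of $\Gamma$. The weight of a $k$-cut in a graph is half the sum of the boundaries of its classes, so $\Gamma'$ also preserves $k$-cuts within $1\pm\frac13$.

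If $\Gamma'$ has at least $k$ components then the answer is $0$. Otherwise, a minimum $k$-cut of the hypergraph is within a factor $2(r-1)$ of the minimum in $\Gamma'$. We list all $k$-cuts within this factor, query the sketch on each, and return the smallest estimate together with its partition. The list has polynomial length and is independent of the sketch, so with high probability all estimates are accurate. This proves the upper bounds of Theorems~\ref{thm:two} and~\ref{thm:many}.

\section{Computing $G$}\label{sec:predictor}

\paragraph{Intuition.}
After hashing every position to $q$ values, we guess that each hash value stands for the heaviest vertex that is mapped to it. For a heavy vertex the guess is usually right, and so we know its label. For a light vertex the guess is useless. However, the light vertices of a tuple with large $\alpha(e)$ all have the same label, so it suffices to read the label of one of them, and this is a linear operation. The boundary between heavy and light differs among the tuples of a cell. We therefore use a telescoping sum that is correct for all boundaries at once.

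\paragraph{The scores.}
We first approximate the heavy vertices. For a view $(i,j,p)$, define a vector $y^{ijp}$ indexed by $V$ by
\[
y^{ijp}_v=\sum_{e:\,v_i=v}w_es(e).
\]
It is a fixed linear image of the vector in~\eqref{eq:local} for $C=V^d$. So with $\ot(q)\le\ot(D)$ bits per vertex we can apply Corollary~\ref{cor:sparse} to it, with $m=dBq$. Call the result $\tilde y^{ijp}$, and define the \emph{score} of $v$ in position $i$ as
\[
a_i(v)=\sum_{j\ne i}\sum_p|\tilde y^{ijp}_v| .
\]
The nonzero terms in $y_v^{ijp}$ all have the same sign, which is determined by whether $v\in S_p$. Hence $|y^{ijp}_v|$ is the weight of the tuples with $v_i=v$ that the view sees, and $\|y^{ijp}\|_1\le W$. In a cut tuple, position $i$ is split with some other position, so $\sum_{j,p}|y^{ijp}_v|\ge W\mu_i(v)$. The two error bounds of Corollary~\ref{cor:sparse} now give
\begin{equation}\label{eq:scores}
a_i(v)\ge W\Big(\mu_i(v)-\frac1q\Big),\qquad\sum_va_i(v)\le2dBW .
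\end{equation}

\paragraph{The grid.}
Pick $h_1,\ldots,h_d:V\to[q]$ independently from a pairwise independent family. The \emph{cell} of $e$ is $(h_1(v_1),\ldots,h_d(v_d))$. For each vertex $u$, position $i$, and cell $c$ with $c_i=h_i(u)$, we keep a counter with the total weight of the tuples in $c$ that have $v_i=u$. These are $dD$ counters per vertex.

\paragraph{The predictor.}
Consider a cell $c$ that contains some tuple of $V^d$. The \emph{owner} of position $i$ is a vertex $o_i$ of maximum score $a_i$ in $h_i^{-1}(c_i)$. Order the positions by non-increasing $a_i(o_i)$, breaking ties arbitrarily. To simplify notation, suppose that the order in this cell is $1,\ldots,d$; otherwise permute the positions and the arguments of $f$ accordingly. Let $\pi_i=x(o_i)$, and for $1\le t\le d-1$ and a label $b$ let
\[
\varphi_t(b)=f(\pi_1,\ldots,\pi_t,b,\ldots,b).
\]
For each tuple $e$ in the cell we define
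\begin{equation}\label{eq:G}
G(e)=\sum_{t=1}^{d-1}\Big(\varphi_t(x(v_{t+1}))-\varphi_t(x(v_t))\Big).
\end{equation}
Clearly $|G(e)|\le2d$, and $G(e)=0$ if $e$ is not cut. Each of the $2(d-1)$ values in~\eqref{eq:G} depends only on the cell and on the vertex in one position. Therefore $\sum_ew_eG(e)$ is a linear combination of the counters, with coefficients that are known at query time.

\begin{lemma}\label{lem:telescope}
If $e$ lies in $c$ and $x(e)=(\pi_1,\ldots,\pi_\ell,b,\ldots,b)$ for some $1\le\ell\le d$ and some label $b$, then $G(e)=f(x(e))$.
\end{lemma}
\begin{proof}
The case $\ell=d$ is the case $\ell=d-1$ with $b=\pi_d$, so assume $\ell<d$. Let $\psi_t=\varphi_t(\pi_t)$. Then $\psi_1=f(\pi_1,\ldots,\pi_1)=0$. For $t<\ell$, the $t$-th summand of~\eqref{eq:G} is $\varphi_t(\pi_{t+1})-\varphi_t(\pi_t)=\psi_{t+1}-\psi_t$. For $t=\ell$ it is $f(x(e))-\psi_\ell$, and for $t>\ell$ it is zero. The total is $f(x(e))$.
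\end{proof}

\paragraph{Bounding the error probability.}
Fix a cut tuple $e$. We may assume $\alpha(e)\ge2/q$, as otherwise the bound in Lemma~\ref{lem:predictor} is trivial. Condition on the scores, which are independent of the grid, and let
\[
\theta=\min_{(i,j)\text{ split in }e}\ \max\{a_i(v_i),a_j(v_j)\}.
\]
By~\eqref{eq:scores}, $\theta\ge W(\alpha(e)-1/q)\ge W\alpha(e)/2$. Let $I$ be the set of positions $i$ with $a_i(v_i)\ge\theta$. By the definition of $\theta$, the set $I$ is nonempty and meets every split pair. So all positions outside $I$ carry the same label.

Say that $e$ is \emph{disturbed} if for some position $i$ there is a vertex $u\ne v_i$ with $a_i(u)\ge\theta$ and $h_i(u)=h_i(v_i)$. By~\eqref{eq:scores}, at most $2dBW/\theta$ vertices have score at least $\theta$ in any one position. Hence
\[
\Pr[e\text{ is disturbed}]\le d\cdot\frac{2dBW}{\theta}\cdot\frac1q\le\frac{4d^2B}{q\,\alpha(e)} .
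\]
Suppose that $e$ is not disturbed, and consider its cell. Each position $i\in I$ is owned by $v_i$, and the owner of every other position has score less than $\theta$. Thus the positions of $I$ come first in the order, and Lemma~\ref{lem:telescope} applies with $\ell=|I|$. This completes the proof of Lemma~\ref{lem:predictor}.

\section{Constructing the Tables}\label{sec:tables}

We now prove Lemma~\ref{lem:tables}. In a $Q\times Q$ table a vertex meets one row and one column, so it can afford $D/Q$ samples for each cell. A large $Q$ gives more samples overall. A small $Q$ is better for tuples that share a heavy pair, because they all fall into one cell.

\paragraph{The construction.}
For every view $(i,j,p)$ and every $Q\in\{1,2,4,\ldots,q\}$ we build $\Theta(\log n)$ independent tables. A table picks $h,h':V\to[Q]$ independently from a pairwise independent family, and puts $e$ in the cell $(h(v_i),h'(v_j))$. To a cell $C$ we associate the vector and the \emph{threshold}
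\[
z^C=\sum_{e\in C}w_es(e)\one_e,\qquad\tau_C=\frac QD\,\|z^C\|_1 .
\]
For each cell we keep the norm sketch of Theorem~\ref{thm:tools}, and the sketch of Lemma~\ref{lem:sample} with $m=D/Q$. The latter sketches make up the second part of the seed. The hash functions and the former sketches make up the first part.

By~\eqref{eq:local}, a vertex $u$ stores data only for the cells in row $h(u)$ and column $h'(u)$. This takes $2Q\cdot\ot(D/Q)=\ot(D)$ bits. The seeds of a table take $Q^2\cdot\ot(D/Q)\le\ot(nD)$ bits, as $Q\le n$. There are $O(\log^3n)$ tables, so the total size is $\ot(nD)$.

\paragraph{Computing $Y$.}
Given $x$, estimate all thresholds within a factor of $2$. For each cut tuple $e\in V^d$, consider its cells in all tables whose view sees $e$, and \emph{assign} $e$ to one with the smallest estimate. Let $\tau(e)$ be the true threshold of that cell. The assignment depends only on the first part of the seed, which we now fix.

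For a cell $C$, put $g^C_e=s(e)g(e)$ if $e$ is assigned to $C$, and $g^C_e=0$ otherwise. Let $Y$ be the sum, over all cells, of the estimates of $\langle z^C,g^C\rangle$. Every cut tuple is assigned exactly once, to a cell in which $s(e)^2=1$, and the estimates are independent. So Lemma~\ref{lem:sample} gives
\begin{equation}\label{eq:tau}
\E[Y]=\sum_ew_eg(e),\qquad
\Var[Y]\le O(\log^2n)\sum_{e\text{ cut}}g(e)^2\tau(e)\min\{w_e,\tau(e)\}.
\end{equation}

\paragraph{Bounding the thresholds.}
Fix a cut tuple $e$ and write $\kappa=\kappa(e)$. Take a split pair $(i,j)$ that attains $\kappa$, and a view $(i,j,p)$ that sees $e$. Let $Q$ be the largest power of two with $Q\le q$ and $Q\kappa\le1$. Then $1/Q\le2\kappa+1/q$.

Consider one table for this view and this $Q$, and let $C$ be the cell of $e$. A tuple falls in $C$ with probability $1$, $1/Q$ or $1/Q^2$, according to whether it agrees with $e$ in both, one or neither of the positions $i$ and $j$. Only cut tuples contribute to $z^C$. Therefore
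\[
\E[\tau_C]\le\frac{QW}D\left(\mu_{ij}(v_i,v_j)+\frac{\mu_i(v_i)+\mu_j(v_j)}Q+\frac1{Q^2}\right)
\le\frac WD\left(Q\kappa^2+2\kappa+\frac1Q\right)\le5\rho(e).
\]
By Markov's inequality, $\tau_C\le10\rho(e)$ with probability at least $\frac12$. With high probability this happens in one of the $\Theta(\log n)$ tables, and then $\tau(e)\le20\rho(e)$. A union bound over the at most $n^d$ cut tuples, together with~\eqref{eq:tau}, proves Lemma~\ref{lem:tables}.

\section{The Lower Bound}\label{sec:lower}

We reduce from the indexing problem. Alice holds $M$ uniform bits and sends one message to Bob, who holds a uniform index. If Bob guesses the indexed bit with probability $\frac12+\Omega(1)$, then the message has $\Omega(M)$ bits, even with shared randomness~\cite{KNR99}. We treat both theorems together: either $k=2$ and $d=2\lfloor r/2\rfloor$, or $k\ge3$ and $d=r$. We assume that $n$ is large in terms of $r$ and $k$.

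\paragraph{The encoding.}
Let $m$ be the largest power of two such that $m\le\frac n{2d}$ and $\epsilon\,m^{d/2}\le2^{-d-4}$, and let $m=1$ if there is none. Put $N=m^d$. Alice builds $\lfloor\frac n{2dm}\rfloor$ vertex-disjoint gadgets, leaving at least $n/2$ vertices isolated. Each gadget encodes $N$ bits, so $M=\Omega(nm^{d-1})=\Omega(\Phi_d)$.

A gadget has parts $U_1,\ldots,U_d$, each a copy of $\{0,1\}^{\log_2m}$. For $b=(b_1,\ldots,b_d)$ and $e=(v_1,\ldots,v_d)$ in $U_1\times\cdots\times U_d$, let $\chi_b(e)=\prod_j(-1)^{b_j\cdot v_j}$. These $N$ functions are orthogonal. Write the bits of the gadget as signs $z_b$. Alice gives the hyperedge $e$ weight $w_e=1$ if $\sum_bz_b\chi_b(e)\ge0$, and weight $0$ otherwise. Define
\[
X_b=\frac1{\sqrt N}\sum_e(2w_e-1)\chi_b(e).
\]
A sum of $N$ independent signs has second moment $N$ and fourth moment at most $3N^2$. By H\"older's inequality its expected absolute value is at least $\sqrt{N/3}$. This and Parseval's identity give, for uniform $z$ and $b$,
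\begin{equation}\label{eq:signal}
\E[z_bX_b]=N^{-3/2}\sum_e\E\Big|\sum_{b'}z_{b'}\chi_{b'}(e)\Big|\ge\frac12,
\qquad \E[X_b^2]=1 .
\end{equation}

\paragraph{The queries.}
Bob wants the bit $z_b$ of some gadget. For $\sigma\in\{\pm1\}^d$, let $A_\sigma$ consist of the vertices $v\in U_j$ with $(-1)^{b_j\cdot v}=\sigma_j$, for $j=1,\ldots,d$. Let $T_\sigma$ be the weight of the hyperedges contained in $A_\sigma$, let $T$ be the weight of the whole gadget, and write $\mathrm{sgn}(\sigma)=\prod_j\sigma_j$. Then
\[
\sum_ew_e\chi_b(e)=\sum_\sigma\mathrm{sgn}(\sigma)\,T_\sigma .
\]
Bob queries one labeling $x_\sigma$ for each $\sigma$.
\begin{itemize}
\item If $k=2$, the classes are $A_\sigma$ and its complement, and $\cut(x_\sigma)=T-T_\sigma-T_{-\sigma}$. Since $d$ is even, $\sum_\sigma\mathrm{sgn}(\sigma)\cut(x_\sigma)=-2\sum_ew_e\chi_b(e)$.
\item If $k\ge3$, the classes are $U_1\setminus A_\sigma$, $(U_2\cup\cdots\cup U_d)\setminus A_\sigma$, and the rest of $V$. Now $\cut(x_\sigma)=T-T_\sigma$, and $\sum_\sigma\mathrm{sgn}(\sigma)\cut(x_\sigma)=-\sum_ew_e\chi_b(e)$.
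\end{itemize}
In both cases the other gadgets are not cut. Bob also relabels $k$ isolated vertices so that there are exactly $k$ nonempty classes, which does not change the weight of the cut.

\paragraph{The decoding.}
Alice sends a constant number of independent sketches. By taking medians, Bob gets $1\pm\epsilon$ estimates of all $2^d$ queries with probability at least $0.99$. Each query has weight at most $N$, so he obtains an estimate $\hat X$ of $X_b$ with error at most $2^{d+1}\epsilon\sqrt N\le\frac18$. (If $m=1$ then each query has weight $0$ or $1$, which its estimate reveals, and there is no error.)

Let $[\cdot]$ denote truncation to $[-4,4]$. Bob guesses $+1$ with probability $\frac12+\frac18[\hat X]$, and $-1$ otherwise. Every real $t$ satisfies $|t-[t]|\le t^2/16$, so by~\eqref{eq:signal},
\[
\E\big[z_b[\hat X]\big]\ge\frac12-\frac1{16}-\frac18-8\cdot0.01>\frac15 .
\]
Bob is therefore right with probability more than $\frac12+\frac1{40}$, and the sketch has $\Omega(\Phi_d)$ bits.

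\paragraph{Minimum cuts.}
Finally, suppose that we have a streaming algorithm for minimum $k$-cut. Alice inserts her hyperedges and uses the memory of the algorithm as her sketch. To query $x_\sigma$, Bob resumes from a copy of this memory and inserts a path through each of the $k$ classes, with weight $N+1$ on every edge. Any other partition into $k$ nonempty parts splits one of these classes, and so has weight more than $N$. Hence the minimum $k$-cut has weight exactly $\cut(x_\sigma)$, and the algorithm answers the query. It must therefore use $\Omega(\Phi_d)$ bits. This completes the proofs of Theorems~\ref{thm:two} and~\ref{thm:many}.

\end{document}
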